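\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{chngcntr}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newdefinition{rema}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{\textbf{On the blow-up rate for semilinear heat equations\\ with general subcritical nonlinearities}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of $u_t=\Delta u+f(u)$ which may change sign. Assume that $f$ satisfies the Ambrosetti--Rabinowitz condition and that $|f(z)|/|z|^p$ is almost decreasing in $|z|$ for some Sobolev subcritical $p$. We show that, on an arbitrary open set, every blow-up solution has the rate of the associated ODE, with asymptotic constants independent of the solution and of the domain. In $\R^n$ we then reach the Sobolev exponent: the ODE rate holds for a class containing $f(u)=|u|^{4/(n-2)}u/\log^a(2+u^2)$ for every $a>0$, although it is known to fail for $a=0$ and $3\le n\le 6$. Finally, we find the exact constant and the limit at blow-up points for all regularly varying nonlinearities of subcritical index.
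\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the problem
\begin{equation}\label{eq:pb}
\left\{
\begin{array}{rcll}
u_t&=&\Delta u+f(u)&\text{in }\Omega\times(0,T),\\
u&=&0&\text{on }\partial\Omega\times(0,T),\\
u(0)&=&u_0\in L^\infty(\Omega),
\end{array}
\right.
\end{equation}
where $\Omega$ is any nonempty open subset of $\R^n$, possibly $\R^n$ itself, and $u$ may change sign. The function $f$ is locally Lipschitz on $\R$, $F(z)=\int_0^zf$, and there are $\mu>2$, $K\ge1$, $z_0>0$ such that
\begin{align}
zf(z)&\ge\mu F(z)>0&&\text{for }|z|\ge z_0,\label{eq:AR}\\
|f(z')|&\le K\,|z'/z|^p\,|f(z)|&&\text{for }|z'|\ge|z|\ge z_0.\label{eq:SC}
\end{align}
Except in Theorem \ref{th:crit}, the exponent is subcritical:
\begin{equation}\label{eq:p}
p>1,\qquad \delta:=\frac4{p-1}-(n-2)>0.
\end{equation}
The model case is
\begin{equation}\label{eq:h}
f(z)=|z|^{p-1}z+h(z),\qquad \vartheta:=\limsup_{|z|\to\infty}\frac{|h(z)|}{|z|^p}<\frac{p-1}{p+3}.
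\end{equation}
Here \eqref{eq:SC} is clear, and \eqref{eq:AR} holds since $\liminf zf/F\ge(p+1)\frac{1-\vartheta}{1+\vartheta}>2$.

Solutions are defined by Duhamel's formula with the Dirichlet heat kernel of $\Omega$, which lies between $0$ and the Gaussian kernel of $\R^n$. There is a unique maximal solution which is bounded on $\Omega\times(0,t)$ for all $t<T$, and it is classical inside $\Omega$. If $\|u_0\|_\infty\le B$, it exists and satisfies $|u|\le B+1$ up to the time
$$\tau_B=\Big(1+\max_{|z|\le B+1}|f(z)|\Big)^{-1}.$$
If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$, and $u$ is said to blow up. A blow-up point is a point $x_0$ such that $u$ is unbounded in every neighborhood of $(x_0,T)$.

Let $v$ be the solution, defined near $T$, of
$$v'=f(v),\qquad v(T)=+\infty.$$
For $h=o(|z|^p)$ one has $v(t)\sim\kappa(T-t)^{-\frac1{p-1}}$ with $\kappa=(p-1)^{-\frac1{p-1}}$. The question is whether every blow-up solution satisfies
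\begin{equation}\label{eq:rate}
c\,v(t)\le\|u(t)\|_\infty\le C\,v(t)\qquad\text{for $t$ close to $T$.}
\end{equation}
The lower bound is elementary (Lemma \ref{le:ode}), so only the upper bound is at stake.

For the pure power, Giga and Kohn \cite{GK87} proved \eqref{eq:rate} in convex domains if $(3n-4)p<3n+8$, or if \eqref{eq:p} holds and $u\ge0$. Giga, Matsui and Sasayama \cite{GMS,GMS2} covered the range \eqref{eq:p} without sign condition. Convexity was removed by Quittner \cite{Q21} for $u\ge0$, and recently by Miura, Takahashi and Zhanpeisov \cite{MTZ} for all solutions in uniformly $C^{2+\alpha}$ domains.

For other nonlinearities and sign-changing solutions in $\R^n$, Nguyen \cite{Ng} proved \eqref{eq:rate} when $|h(z)|\le M(|z|^p\log^{-a}(2+z^2)+1)$ with $a>1$, under similar bounds on $h'$ and $h''$. Nguyen and Zaag \cite{NZ} reached $a>0$ for multiples of $|z|^{p-1}z\log^{-a}(2+z^2)$, and Hamza and Zaag \cite{HZ} treated $f(z)=|z|^{p-1}z\log^a(2+z^2)$, $a\in\R$, always with $p$ subcritical. These proofs correct the Giga--Kohn energy in similarity variables to make it monotone, and then use the bootstrap argument of \cite{Q99}. For a general $h=o(|z|^p)$, the error in the derivative of this energy need not be integrable in time. For \emph{nonnegative} solutions, Liouville theorems give \eqref{eq:rate} for regularly varying $f$ of subcritical index (Souplet \cite{So}, Quittner and Souplet \cite{QS}). This approach is not available here, since the power equation has bounded sign-changing steady states in $\R^n$.

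We use instead the ordinary energy, localized at a scale $r$. By \eqref{eq:AR}, $\ell(z)=z/\sqrt{F(z)}$ decreases to $0$ on $[z_0,\infty)$. We set
\begin{equation}\label{eq:Psi}
\Psi=\ell^{-1},\quad\text{so that}\quad F(\Psi(r))=r^{-2}\Psi(r)^2,\qquad\Theta(r)=r^{n-2}\Psi(r)^2.
\end{equation}
Thus $\Psi(r)$ is comparable to $v(T-r^2)$, and $\Theta(r)$ is the natural unit of energy in a ball of radius $r$. A constant is called \emph{universal} if it depends only on $n,\mu,p,K$. Our basic estimate is the following:

\begin{theo}[\textbf{Energy bound at all scales}]\label{th:energy}
Assume \eqref{eq:AR}--\eqref{eq:p}. There are a universal $C$ and, for each $B\ge1$, a radius $r_*=r_*(n,f,B)>0$ with the following property. If $\|u_0\|_\infty\le B$, $x_0\in\R^n$, $0<r\le r_*$, $\tau_B/2\le t\le B$ and $t+r^2\le T$, then
$$\int_{t-r^2}^{t}\int_\Omega\Big(u_t^2+\frac{|\nabla u|^2+|F(u)|}{r^2}\Big)e^{-\frac{|x-x_0|}r}\,dx\,dt'\le C\,\Theta(r).$$
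\end{theo}

\noindent The blow-up rate follows from it without any bootstrap argument:

\begin{theo}[\textbf{Blow-up rate for equation \eqref{eq:pb}}]\label{th:rate}
Assume \eqref{eq:AR}--\eqref{eq:p} and let $\Omega$ be any open set. There are universal $c,C>0$ such that:\\
$(i)$ For each $B\ge1$ there is $\Lambda=\Lambda(n,f,B)$ such that, if $\|u_0\|_\infty\le B$, $t\le B$, $t<T$ and $\|u(t)\|_\infty\ge\Lambda$, then $u$ blows up and
$$T-t\le C\,\frac{\|u(t)\|_\infty}{f(\|u(t)\|_\infty)}.$$
$(ii)$ Every blow-up solution satisfies \eqref{eq:rate}.
\end{theo}

\begin{rema}
Theorem \ref{th:rate} contains the rates of \cite{GMS,GMS2,Ng,NZ,HZ,MTZ}. In \eqref{eq:h}, no decay of $h/|z|^p$ and no growth bound on derivatives of $h$ is required. For instance, $h(z)=\vartheta|z|^{p-1}z\sin\log(1+z^2)$ is allowed, and then $f$ is not regularly varying. No regularity of $\partial\Omega$ is needed.
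\end{rema}

\begin{rema}
At a fixed scale our tools are known ones: exponential weights as for extended gradient systems (see e.g.\ \cite{GS}), the multipliers of \cite{CL,GK87}, and an exponential correction of the energy as in \cite{Ng}. The new step is the passage from scale $r$ to scale $\eta r$. It multiplies a large energy by a constant \emph{independent of $\eta$}, whereas the unit $\Theta$ grows like $\eta^{-\delta}$. This gives a contraction, which replaces the monotonicity formula.
\end{rema}

Let now $n\ge3$, $2^*=\frac{2n}{n-2}$ and $p_S=2^*-1$. For $f(z)=|z|^{p_S-1}z$ and $3\le n\le6$, some solutions violate \eqref{eq:rate} \cite{DMWZZ,Sch,DMW,Ha}, while for $n\ge7$ nonnegative solutions satisfy it \cite{WW}. Between this case and \eqref{eq:p} lie the nonlinearities which are $o(|z|^{p_S})$ with no gain of a power. The contraction is lost there, but a different argument applies.

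\begin{theo}[\textbf{Blow-up rate up to the Sobolev exponent}]\label{th:crit}
Let $n\ge3$ and $\Omega=\R^n$. Let $f$ be odd and locally Lipschitz. Assume that, for large $z$, $F(z)>0$ and $q(z)=zf(z)/F(z)$ is monotone, with $\lim_{z\to\infty}q(z)>2$. If
\begin{equation}\label{eq:o}
f(z)=o(z^{p_S})\qquad\text{as }z\to+\infty,
\end{equation}
then every blow-up solution satisfies \eqref{eq:rate} for some $c,C>0$.
\end{theo}

\begin{rema}
No rate is imposed in \eqref{eq:o}. One may take $f(z)=z^{p_S}(\log z)^{-a}$ or $z^{p_S}(\log\log z)^{-a}$ for large $z$, with any $a>0$. By the examples just quoted, $o$ cannot be replaced by $O$, at least for $3\le n\le6$. We know of no earlier result of this kind, even for nonnegative solutions.
\end{rema}

Our last result gives the optimal constant. It concerns functions $f$ which are positive for large $z$ and regularly varying, in the sense that
\begin{equation}\label{eq:RV}
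\lim_{z\to+\infty}\frac{f(Lz)}{f(z)}=|L|^{p-1}L\qquad\text{for all }L\ne0.
\end{equation}
This includes \eqref{eq:h} with any $h=o(|z|^p)$.

\begin{theo}[\textbf{Exact rate and limit at a blow-up point}]\label{th:lim}
Let $\Omega=\R^n$, assume \eqref{eq:p} and \eqref{eq:RV}, and let $u$ blow up at time $T$. Then $\|u(t)\|_\infty/v(t)\to1$ as $t\to T$. At every blow-up point $x_0$,
$$\lim_{t\to T}\frac{u(x_0+y\sqrt{T-t},t)}{v(t)}=\pm1,\quad\text{uniformly for $y$ in compact sets.}$$
\end{theo}

\begin{rema}
For the pure power, see \cite{GK89,MZ}. The limit at blow-up points was obtained in \cite{Ng,NZ} for the perturbations described above, and in \cite{Ch,FII} for nonnegative solutions under quantitative assumptions on $f$. We deduce Theorem \ref{th:lim} from Theorem \ref{th:rate} and the Liouville theorem of Merle and Zaag \cite{MZ}.
\end{rema}

\begin{rema}
We do not know whether \eqref{eq:rate} holds in \eqref{eq:h} for all $\vartheta<1$, nor whether the monotonicity of $q$ can be dropped in Theorem \ref{th:crit}.
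\end{rema}

The paper is organized as follows. Theorems \ref{th:energy} and \ref{th:rate} are proved in Section \ref{s:loc}, Theorem \ref{th:crit} in Section \ref{s:crit}, and Theorem \ref{th:lim} in Section \ref{s:lim}. The appendices contain elementary facts on $f$ and the justification of the energy identities in an arbitrary open set.

\section{A local Lyapunov functional}\label{s:loc}
We first construct a Lyapunov functional at a fixed scale and bound it from below by a blow-up criterion. We then iterate over the scales to get Theorem \ref{th:energy}, and deduce Theorem \ref{th:rate}. In this section $c,C,C_i$ are positive and universal, and $C(\eta)$ also depends on $\eta$.

Fix $x_0\in\R^n$ and a finite time $b\in(0,T]$. For $0<r\le r_0$, with $r_0$ given in Lemma \ref{le:f}, set
$$U(y,\tau)=\frac{u(x_0+ry,b+r^2\tau)}{\Psi(r)},\qquad y\in\Omega_r=\frac{\Omega-x_0}r,\quad-\frac b{r^2}<\tau<0.$$
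By \eqref{eq:Psi}, $U$ solves
\begin{equation}\label{eq:U}
U_\tau=\Delta U+f_r(U),\qquad F_r(\zeta)=\frac{F(\Psi(r)\zeta)}{F(\Psi(r))},\quad f_r=F_r'.
\end{equation}
Let $\varphi(y)=e^{-|y|}$, so that $|\nabla\varphi|\le\varphi$. With integrals over $\Omega_r$, define
\begin{align*}
E_r&=\int\Big(\frac12|\nabla U|^2-F_r(U)\Big)\varphi,& P_r&=\int U_\tau^2\varphi,\\
D_r&=\int\big(|\nabla U|^2+|F_r(U)|\big)\varphi,& Y_r&=\int U^2\varphi.
\end{align*}
In the original variables, at time $t=b+r^2\tau$,
\begin{equation}\label{eq:orig}
\Theta(r)D_r=\int_\Omega\big(|\nabla u|^2+|F(u)|\big)e^{-\frac{|x-x_0|}r}dx,\qquad
\Theta(r)P_r=r^2\int_\Omega u_t^2e^{-\frac{|x-x_0|}r}dx.
\end{equation}
We drop the index $r$ when the scale is fixed.

\subsection{Existence of a Lyapunov functional at a fixed scale}

\begin{lemm}\label{le:lya}
Let $\alpha=\frac{\mu}{2(\mu-1)}<1$. There are universal $C_0,C_1,\gamma,\theta>0$ such that, for a.e.\ $\tau$,
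\begin{align}
D&\le C_0E+C_1(1+P)^\alpha,\label{eq:coer}\\
H'&\le\gamma H-\tfrac14(1+P),\qquad\text{where }H=E+\theta.\label{eq:lya}
\end{align}
In particular, $e^{-\gamma\tau}H$ is decreasing.
\end{lemm}

\begin{proof}
Multiplying \eqref{eq:U} by $U_\tau\varphi$ and by $U\varphi$ (see Lemma \ref{le:id}), we get
\begin{align}
E'&=-P-\int U_\tau\nabla U\cdot\nabla\varphi\le-\frac12P+\frac12D,\label{eq:id1}\\
\frac12Y'=\int UU_\tau\varphi&=-\int|\nabla U|^2\varphi-\int U\nabla U\cdot\nabla\varphi+\int Uf_r(U)\varphi.\label{eq:id2}
\end{align}
By Lemma \ref{le:f}$(iv)$, $Uf_r(U)\ge\mu F_r(U)-1$ and $F_r\ge|F_r|-2$. Since
$$-|\nabla U|^2+\mu F_r=-\frac{\mu+2}2\Big(\frac12|\nabla U|^2-F_r\Big)+\frac{\mu-2}4|\nabla U|^2+\frac{\mu-2}2F_r,$$
identity \eqref{eq:id2} gives
$$\frac{\mu-2}4D\le\frac{\mu+2}2E+\sqrt{YP}+\sqrt{YD}+C.$$
The same lemma and H\"older's inequality give $Y\le C(1+D)^{2/\mu}$. As $\mu>2$, Young's inequality yields
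$$\sqrt{YP}+\sqrt{YD}\le\frac{\mu-2}8D+C(1+P)^\alpha.$$
This proves \eqref{eq:coer}. Inserting it in \eqref{eq:id1} and using $\alpha<1$, we obtain \eqref{eq:lya} with $\gamma=C_0/2$ and $\theta$ large.
\end{proof}

\subsection{A blow-up criterion}
Since $U$ exists for all $\tau<0$, its energy cannot be too negative:

\begin{lemm}\label{le:low}
For all $\tau\in(-b/r^2,0)$, we have $H(\tau)\ge-C|\tau|^{-\frac\mu{\mu-2}}$.
\end{lemm}

\begin{proof}
Suppose $H(\tau_1)<0$. By Lemma \ref{le:lya}, $g=-H$ is positive on $[\tau_1,0)$. From \eqref{eq:coer} and $D\ge0$, we have $g\le-E\le C(1+P)^\alpha$. Hence \eqref{eq:lya} gives $g'\ge cg^{1/\alpha}$. Integrating over $(\tau_1,0)$, we find $g(\tau_1)^{1-1/\alpha}\ge c|\tau_1|$, and $\frac1\alpha-1=\frac{\mu-2}\mu$.
\end{proof}

\subsection{Boundedness of the energy at all scales}
Theorem \ref{th:energy} rests on the next estimate. Its point is that the coefficient of $N$ does not depend on $\eta$.

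\begin{lemm}[\textbf{Key estimate}]\label{le:key}
Let $r\le r_0$, $2\le A\le b/r^2$, $0<2\eta^2\le A-1$ and $N=\int_{-A}^{1-A}D_r\,d\tau$. Then
$$\int_{1-A}^{-\eta^2}P_r\,d\tau+\frac1{\eta^2}\int_{-2\eta^2}^{-\eta^2}D_r\,d\tau\le Ce^{\gamma A}(N+1)+C(\eta).$$
\end{lemm}

\begin{proof}[\textbf{Proof of Theorem \ref{th:energy} admitting Lemma \ref{le:key}}]
Let $R=\min\{r_0,\sqrt{\tau_B/6}\}$ and fix $b$ with $\tau_B/2\le b\le\min\{T,B+1\}$. Note that $b\ge3R^2$. For $r\le R$, set
$$N(r)=\int_{-2}^{-1}D_r(\tau)\,d\tau.$$
The weight in \eqref{eq:orig} increases with $r$, so $\Theta(\eta r)D_{\eta r}(\tau)\le\Theta(r)D_r(\eta^2\tau)$ for $\eta\le1$. By Lemma \ref{le:f}$(iii)$, $\Theta(r)\le C\eta^\delta\Theta(\eta r)$. Lemma \ref{le:key} with $A=2$ therefore gives
$$N(\eta r)\le C_2\,\eta^\delta N(r)+C(\eta),\qquad0<\eta\le\tfrac12.$$
Since $\delta>0$, there is a universal $\eta_0\le\frac12$ such that
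\begin{equation}\label{eq:contr}
N(\eta_0r)\le\tfrac12N(r)+C_3\qquad\text{for all }r\le R.
\end{equation}

To start the iteration, let $r\in[\eta_0R,R]$ and $A=b/r^2$. Then $3\le A\le(B+1)/(\eta_0R)^2$. The interval $(-A,1-A)$ corresponds to $0<t<r^2\le\tau_B$, where $|u|\le B+1$. Integrating \eqref{eq:id2} over this interval bounds $\int_{-A}^{1-A}D_r$ in terms of $n,f,B$. Lemma \ref{le:key} with $\eta=1$ then gives $N(r)\le N_0(n,f,B)$.

By \eqref{eq:contr}, $N(\eta_0^kr)\le2^{-k}N_0+2C_3$ for these $r$ and all $k\ge0$. Hence there is $r_*=r_*(n,f,B)\le R/2$ such that $N(r)\le2C_3+1$ for all $r\le2r_*$. For $r\le r_*$, Lemma \ref{le:key} at scale $2r$, with $A=2$ and $\eta=\frac12$, also gives $\int_{-1}^{-1/4}P_{2r}\le C$. These bounds are uniform in $x_0$ and $b$. Taking $b=t+r^2$ and using \eqref{eq:orig} and $\Theta(2r)\le C\Theta(r)$, we obtain the theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{le:key}}]
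Let $-A<\tau_1<1-A<\tau<0$. From \eqref{eq:lya} and $E\le D$,
$$H(\tau)+\frac14\int_{1-A}^\tau(1+P)\le e^{\gamma(\tau-\tau_1)}H(\tau_1)\le e^{\gamma A}\big(D(\tau_1)+\theta\big).$$
Averaging in $\tau_1$, we may replace the right-hand side by $X=e^{\gamma A}(N+\theta)$. Thus $E\le X$ on $(1-A,0)$, and by Lemma \ref{le:low},
$$\int_{1-A}^{-\eta^2}(1+P)\le Z:=4X+C\eta^{-\frac{2\mu}{\mu-2}}.$$
Now \eqref{eq:coer}, Jensen's inequality and Young's inequality (recall that $\alpha<1$) give
$$\frac1{\eta^2}\int_{-2\eta^2}^{-\eta^2}D\le C_0X+C_1\eta^{-2\alpha}Z^\alpha\le C_0X+Z+C(\eta).$$
This proves Lemma \ref{le:key}, and with it Theorem \ref{th:energy}.
\end{proof}

\subsection{The blow-up rate}
We use Theorem \ref{th:energy} at two scales larger than the natural scale $\lambda$ of a maximum of $|u|$. The first shows that $u$ was small near this point at a slightly earlier time. The second shows that $u$ has hardly changed since then.

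\begin{proof}[\textbf{Proof of Theorem \ref{th:rate}}]
$(i)$ Let $M=\sup_{t'\le t}\|u(t')\|_\infty\ge\Lambda$ and $\lambda=\ell(M)$, so that $\Psi(\lambda)=M$. We take $\Lambda>2(B+1)$, and we may assume $\lambda$ as small as needed in terms of $n,f,B$. Choose $(x_0,t_0)\in\Omega\times(\tau_B,t]$ with $|u(x_0,t_0)|\ge M/2$. By Lemma \ref{le:f}$(iv)$, $|f(z)|\le C_4M\lambda^{-2}$ for $|z|\le M$. Put
$$t_1=t_0-\frac{\lambda^2}{4C_4}\ge\frac{\tau_B}2,\qquad V(y,t')=\frac{u(x_0+\lambda y,t')}M,$$
and let $\|\cdot\|$ be the norm of $L^2(\Omega_\lambda,\varphi\,dy)$. Duhamel's formula on $(t_1,t_0)$ and the Gaussian bound give
$$\frac12\le C\int_{\Omega_\lambda}e^{-C_4|y|^2}|V(y,t_1)|\,dy+\frac14,\qquad\text{hence}\qquad\|V(t_1)\|^2\ge c_0,$$
with $c_0>0$ universal.

Let $\varepsilon\in(0,1)$ and $1\le L_1\le L_2$ be universal constants to be chosen. We may assume $L_2\lambda\le r_*$ and $\varepsilon M\ge2z_0$. Suppose that
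\begin{equation}\label{eq:long}
T-t_1\ge L_2^2\lambda^2.
\end{equation}
By Theorem \ref{th:energy} at time $t_1$ with $r=L_1\lambda$, there is $t_2\in(t_1-L_1^2\lambda^2,t_1)$ such that
$$\int|F_\lambda(V(t_2))|\varphi\le C\,\frac{\Theta(L_1\lambda)}{\Theta(\lambda)}\le CL_1^{-\delta}.$$
By Lemma \ref{le:f}$(v)$, it follows that $\|V(t_2)\|^2\le C\varepsilon^2+C\varepsilon^{1-p}L_1^{-\delta}$. Next, Theorem \ref{th:energy} with $r=L_2\lambda$ gives
$$\|V(t_1)-V(t_2)\|^2\le\frac{t_1-t_2}{\lambda^2\Theta(\lambda)}\int_{t_2}^{t_1}\!\!\int_\Omega u_t^2e^{-\frac{|x-x_0|}\lambda}\le CL_1^2\,\frac{\Theta(L_2\lambda)}{\Theta(\lambda)}\le CL_1^2L_2^{-\delta}.$$
Altogether,
$$c_0\le C\big(\varepsilon^2+\varepsilon^{1-p}L_1^{-\delta}+L_1^2L_2^{-\delta}\big).$$
This is false if we choose $\varepsilon$ small, then $L_1$ large, then $L_2$ large. So \eqref{eq:long} fails, and
$$T-t\le L_2^2\,\ell(M)^2\le L_2^2\,\ell(\|u(t)\|_\infty)^2.$$
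Since $\ell(z)^2\le Cz/f(z)$ by Lemma \ref{le:f}$(i)$, this proves $(i)$.

$(ii)$ Take $B\ge\max\{1,T,\|u_0\|_\infty\}$. For $t$ near $T$, the last display reads $\|u(t)\|_\infty\le\Psi(\sqrt{T-t}/L_2)$. We conclude by Lemmas \ref{le:f}$(iii)$ and \ref{le:ode}.
\end{proof}

\section{Blow-up rate at the Sobolev exponent}\label{s:crit}
We prove Theorem \ref{th:crit} here. Since $(\log F)'=q/z$ and $F=o(z^{2^*})$, the limit of $q$ is at most $2^*$. If it is smaller, then $f=qF/z$ satisfies \eqref{eq:AR}--\eqref{eq:p} for some $p$, and Theorem \ref{th:rate} applies. If it equals $2^*$, then $q$ cannot be nonincreasing, because this would give $F\ge cz^{2^*}$. So we may assume that
$$q\text{ is nondecreasing on }[z_0,\infty),\qquad\mu:=q(z_0)>2,\qquad q(z)\to2^*.$$
Then \eqref{eq:AR} and \eqref{eq:SC} hold with $p=p_S$, and Appendix A applies with $\delta=0$. In this section, constants may depend on $f$ and $u$.

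For $s\ge s_0=-2\log\ell(z_0)$, set
$$\psi(s)=\Psi(e^{-s/2}),\qquad\nu(s)=q(\psi(s)),\qquad\beta(s)=\frac1{\nu(s)-2}.$$
From $F(\psi)=e^s\psi^2$ we get $\psi'=\beta\psi$. The functions $\nu$ and $\beta$ are locally Lipschitz and monotone, with $\nu\nearrow2^*$ and $\beta\searrow\frac{n-2}4$. As $r\to0$,
\begin{equation}\label{eq:conv}
\frac{\Psi(Lr)}{\Psi(r)}\to L^{-\frac{n-2}2},\qquad F_r(\zeta)\to|\zeta|^{2^*},\qquad f_r(\zeta)\to2^*|\zeta|^{2^*-2}\zeta,
\end{equation}
for $L>0$ and locally uniformly in $\zeta\in\R$. Indeed, for $\zeta>0$ and $r$ small we have $\log F_r(\zeta)=\int_1^\zeta q(\Psi(r)\zeta')\frac{d\zeta'}{\zeta'}$ and $\zeta f_r(\zeta)=q(\Psi(r)\zeta)F_r(\zeta)$, while Lemma \ref{le:f}$(iv)$ controls $f_r$ near $\zeta=0$.

Fix $t_1\in(0,T)$ with $T-t_1\le r_0^2$, and let $t_2=(t_1+T)/2$. For $x_0\in\R^n$ and $b\in[t_2,T]$, we introduce the similarity variables
$$y=\frac{x-x_0}{\sqrt{b-t}},\qquad s=-\log(b-t),\qquad w(y,s)=w_{x_0,b}(y,s)=\frac{u(x,t)}{\psi(s)},$$
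for $s\ge s_1=-\log(b-t_1)$. With $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$, $G(\cdot,s)=F_{e^{-s/2}}$ and $g=\partial_wG$, we have
\begin{equation}\label{eq:w}
w_s=\frac1\rho\,\mathrm{div}(\rho\nabla w)-\beta w+g(w,s).
\end{equation}
By parabolic regularity, $w$, $\nabla w$, $\nabla^2w$ and $w_s/(1+|y|)$ are bounded on bounded intervals of $s$. This justifies the integrations by parts below. The Giga--Kohn energy is
$$\E[w](s)=\int_{\R^n}\Big(\frac12|\nabla w|^2+\frac\beta2w^2-G(w,s)\Big)\rho\,dy.$$
For the limiting equation, the energy of the nonzero constant solutions is
\begin{equation}\label{eq:Estar}
E_*=\max_{\zeta\in\R}\Big(\frac{n-2}8\zeta^2-|\zeta|^{2^*}\Big)=\frac1n\Big(\frac{n-2}4\Big)^{\frac n2}(2^*)^{-\frac{n-2}2}.
\end{equation}
Theorem \ref{th:crit} follows from two facts. First, \eqref{eq:o} forces the energy down to the level $E_*$.

\begin{prop}[\textbf{Asymptotic bound on the energy}]\label{pr:ent}
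Uniformly in $x_0\in\R^n$, $b\in[t_2,T]$ and $s\ge s_1$,
\begin{equation}\label{eq:bd}
\int_s^{s+1}\!\!\int\big(w_s^2+|\nabla w|^2+w^2\big)\rho\le C.
\end{equation}
Moreover,
\begin{equation}\label{eq:ent}
\limsup_{s\to\infty}\ \sup_{x_0,b}\ \E[w_{x_0,b}](s)\le E_*.
\end{equation}
\end{prop}

\noindent Second, this level is too low for concentration to occur. Comparing the energies at all centers and scales with that of the constants is in the spirit of the entropy used in \cite{WWW}. For $a\in\R^n$ and $\sigma>0$, let
$$\E_{a,\sigma}[\phi]=(4\pi)^{-\frac n2}\int\Big(\frac12|\nabla\phi|^2+\frac{n-2}{8\sigma}\phi^2-|\phi|^{2^*}\Big)e^{-\frac{|y-a|^2}{4\sigma}}dy.$$

\begin{prop}[\textbf{Rigidity}]\label{pr:rig}
Let $V$ be a bounded solution of
\begin{equation}\label{eq:V}
V_\tau=\Delta V+2^*|V|^{2^*-2}V\qquad\text{in }\R^n\times(-\infty,0],
\end{equation}
with $V_\tau\in L^2(\R^n\times(-\infty,0))$ and $\E_{a,\sigma}[V(\tau)]\le E_*$ for all $a,\sigma,\tau$. Then $V\equiv0$.
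\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{th:crit} admitting Propositions \ref{pr:ent} and \ref{pr:rig}}]
The lower bound is in Lemma \ref{le:ode}. Suppose that $\|u(t_k')\|_\infty/v(t_k')\to\infty$ for some $t_k'\to T$. Let $M_k=\sup_{t\le t_k'}\|u(t)\|_\infty$ and $\lambda_k=\ell(M_k)$. Choose $x_k$ and $t_k''\le t_k'$ with $|u(x_k,t_k'')|\ge M_k/2$. Then $t_k''\to T$, and Lemmas \ref{le:f}$(iii)$ and \ref{le:ode} give
\begin{equation}\label{eq:II}
(T-t_k'')/\lambda_k^2\to\infty.
\end{equation}
For $\tau\le0$, the functions $V_k(y,\tau)=M_k^{-1}u(x_k+\lambda_ky,t_k''+\lambda_k^2\tau)$ satisfy $|V_k|\le1$ and $\partial_\tau V_k=\Delta V_k+f_{\lambda_k}(V_k)$. By parabolic estimates, their gradients are uniformly bounded on bounded time intervals. Along a subsequence, $V_k\to V$ and $\nabla V_k\to\nabla V$ locally uniformly, and $\partial_\tau V_k\rightharpoonup V_\tau$ in $L^2_{loc}$. By \eqref{eq:conv}, $V$ solves \eqref{eq:V}, and $|V(0,0)|\ge\frac12$.

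Fix $a$, $\sigma$ and $\tau\le0$. Take $x_0=x_k+\lambda_ka$, $b=t_k''+\lambda_k^2(\tau+\sigma)$ and $s=-\log(\lambda_k^2\sigma)$. By \eqref{eq:II}, $b\in[t_2,T]$ for large $k$, and
$$w_{x_0,b}(y,s)=\frac{\Psi(\lambda_k)}{\Psi(\lambda_k\sqrt\sigma)}V_k(a+\sqrt\sigma y,\tau)\longrightarrow\sigma^{\frac{n-2}4}V(a+\sqrt\sigma y,\tau).$$
Dominated convergence, \eqref{eq:conv} and \eqref{eq:ent} give $\E_{a,\sigma}[V(\tau)]\le E_*$.

Next, a change of variables shows that
$$u_t^2\,dx\,dt=\Theta(e^{-s/2})\Big(w_s+\frac y2\cdot\nabla w+\beta w\Big)^2dy\,ds.$$
Fix $L\ge1$ and use \eqref{eq:bd} with $x_0=x_k$ and $b=t_k''+L^2\lambda_k^2$, on the region $|y|\le1$, $L\lambda_k\le e^{-s/2}\le\sqrt2L\lambda_k$. For large $k$ we get
$$\int_{-L^2}^0\int_{|y|<L}(\partial_\tau V_k)^2\le C\,\frac{\Theta(L\lambda_k)}{\Theta(\lambda_k)}\le C,$$
with $C$ independent of $L$. Hence $V_\tau\in L^2(\R^n\times(-\infty,0))$. Proposition \ref{pr:rig} gives $V\equiv0$, a contradiction.
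\end{proof}

\subsection{Asymptotic bound on the energy}
Let $\mathcal R=wg-\nu G$, so that $\partial_sG=\beta\mathcal R$. The monotonicity of $q$ is used only in the following lemma.

\begin{lemm}[\textbf{A Lyapunov functional for equation \eqref{eq:w}}]\label{le:lya2}
There is a bounded, nonnegative $\xi\in L^1(s_0,\infty)$, depending only on $f$, such that $\mathcal R\ge-\xi(s)$. The functional $\mathcal J(s)=\E[w](s)+\int_s^\infty\beta\xi$ satisfies
\begin{equation}\label{eq:J}
\mathcal J'\le-\int\big(w_s^2+\beta\mathcal R_+\big)\rho.
\end{equation}
\end{lemm}

\begin{proof}
If $\psi|w|\le z_0$, then $|\mathcal R|\le C/F(\psi)\le Ce^{-s}$. Otherwise $\mathcal R=(q(\psi|w|)-q(\psi))G$, which is nonnegative for $|w|\ge1$. In the remaining case, $\psi(s)|w|=\psi(s')$ for some $s'\in[s_0,s]$. Then $G=e^{s'-s}w^2\le e^{s'-s}$, and $-\mathcal R\le(\nu(s)-\nu(s'))e^{s'-s}$. So we can take
$$\xi(s)=Ce^{-s}+\int_{s_0}^se^{s''-s}\nu'(s'')\,ds'',$$
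which is bounded and integrable because $0\le\nu'\in L^1$. Multiplying \eqref{eq:w} by $w_s\rho$, we find
$$\frac d{ds}\E[w]=-\int w_s^2\rho-\beta\int\mathcal R\rho+\frac{\beta'}2\int w^2\rho.$$
As $\beta'\le0$, \eqref{eq:J} follows.
\end{proof}

The next identity is a time-dependent version of the Pohozaev identity of Giga and Kohn \cite{GK85}.

\begin{lemm}[\textbf{Pohozaev identity}]\label{le:poh}
Let $\chi(y)=n-\frac12|y|^2$ and $\omega(s)=\frac{n-2}2(2^*-\nu(s))\ge0$. Then
\begin{multline*}
\omega\int|\nabla w|^2\rho+\frac{\nu-2}4\int|y|^2|\nabla w|^2\rho\\
=-\frac12\frac d{ds}\int\chi w^2\rho-\nu\int w_s\,(y\cdot\nabla w)\rho+\int\chi\mathcal R\rho.
\end{multline*}
\end{lemm}

\begin{proof}
Note that $\mathrm{div}(y\rho)=\chi\rho$ and $\nabla\chi=-y$. Multiplying \eqref{eq:w} by $(y\cdot\nabla w)\rho$ and by $\chi w\rho$, we obtain
\begin{align*}
\int w_s(y\cdot\nabla w)\rho&=-\int|\nabla w|^2\rho+\int\chi\Big(\frac12|\nabla w|^2+\frac\beta2w^2-G\Big)\rho,\\
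\frac12\frac d{ds}\int\chi w^2\rho&=\int\chi\Big(-|\nabla w|^2-\Big(\frac12+\beta\Big)w^2+wg\Big)\rho.
\end{align*}
Add $\nu$ times the first identity to the second. The terms in $w^2$ cancel, since $\beta(\nu-2)=1$. The coefficient of $|\nabla w|^2\rho$ is $-\nu+\frac{\nu-2}2\chi=-\omega-\frac{\nu-2}4|y|^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{pr:ent}}]
All bounds below are uniform in $x_0$ and $b$. Since $u(t_1)$ and $\nabla u(t_1)$ are bounded, $\mathcal J(s)\le\mathcal J(s_1)\le C$. Let $Y=\int w^2\rho$. Multiplying \eqref{eq:w} by $w\rho$ and using Lemma \ref{le:f}$(iv)$ and Jensen's inequality, we get
\begin{equation}\label{eq:Y}
\begin{aligned}
\frac12Y'=-2\E[w]+\int(wg-2G)\rho&\ge-2\mathcal J+(\mu-2)\int|G|\rho-C\\
&\ge-2\mathcal J+cY^{\mu/2}-C'.
\end{aligned}
\end{equation}
We argue as in the blow-up criterion of \cite{MZ,Ng}. If the last expression were positive at some time, then $Y$ would blow up in finite time, because $\mathcal J$ is nonincreasing and $\mu>2$. Hence $cY^{\mu/2}\le2\mathcal J+C'$ for all $s\ge s_1$. So $Y$ and $|\mathcal J|$ are bounded, and by \eqref{eq:J},
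\begin{equation}\label{eq:diss}
\int_{s_1}^\infty\!\!\int\big(w_s^2+\mathcal R_+\big)\rho\le C.
\end{equation}
Integrating the first line of \eqref{eq:Y} gives $\int_s^{s+1}\!\int|G|\rho\le C$. Since $\frac12\int|\nabla w|^2\rho\le\mathcal J+\int|G|\rho$, we obtain \eqref{eq:bd}.

In Lemma \ref{le:poh}, we now use
$$\chi\mathcal R\le n\mathcal R_++\frac12|y|^2\xi,\qquad\nu|w_s||y||\nabla w|\le\frac{\nu-2}4|y|^2|\nabla w|^2+\frac{\nu^2}{\nu-2}w_s^2.$$
Integrating over $(s_1,s)$ and using \eqref{eq:diss}, we find
$$\int_{s_1}^s\omega\int|\nabla w|^2\rho\le C+\frac14\int|y|^2w(s)^2\rho.$$
The identity $\int\chi w^2\rho=-2\int w(y\cdot\nabla w)\rho$ implies $\int|y|^2w^2\rho\le C\int(w^2+|\nabla w|^2)\rho$. By \eqref{eq:bd}, this quantity is bounded at some time in every unit interval. Therefore
\begin{equation}\label{eq:om}
\int_{s_1}^\infty\omega(s)\int|\nabla w|^2\rho\,dy\,ds\le C.
\end{equation}
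On the other hand, $\frac d{ds}\log\big(\psi^{2^*}/F(\psi)\big)=\beta(2^*-\nu)$, and $\psi^{2^*}/F(\psi)\to\infty$ by \eqref{eq:o}. Thus $\int^\infty\omega=\infty$.

Let $\varepsilon>0$. By \eqref{eq:conv}, and since $G(\zeta,s)\ge|\zeta|^\mu$ for $|\zeta|\ge1$, there is $S\ge-\log(t_2-t_1)$ such that
$$\sup_{\zeta\in\R}\Big(\frac{\beta(s)}2\zeta^2-G(\zeta,s)\Big)+\int_s^\infty\beta\xi\le E_*+\varepsilon\qquad\text{for }s\ge S.$$
Choose $S'$ with $\int_S^{S'}\omega>C/\varepsilon$, where $C$ is the constant in \eqref{eq:om}. For each $(x_0,b)$, there is then $s'\in[S,S']$ at which $\int|\nabla w|^2\rho\le\varepsilon$. Hence, for all $s\ge S'$,
$$\E[w](s)\le\mathcal J(s)\le\mathcal J(s')\le E_*+2\varepsilon.$$
As $S'$ does not depend on $(x_0,b)$, this proves \eqref{eq:ent}.
\end{proof}

\subsection{Rigidity}

\begin{proof}[\textbf{Proof of Proposition \ref{pr:rig}}]
Suppose $V\not\equiv0$. We first produce a steady state. By uniqueness for the Cauchy problem, $m_j=\sup_{\R^n\times(-\infty,-j]}|V|$ is positive for all $j$. Choose $a_j$ and $\tau_j\le-j$ with $|V(a_j,\tau_j)|\ge m_j/2$, and set
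$$W_j(y,\tau)=m_j^{-1}V(a_j+l_jy,\tau_j+l_j^2\tau),\qquad l_j=m_j^{-\frac2{n-2}}.$$
Then $W_j$ solves \eqref{eq:V} and $|W_j|\le1$. By scaling, $\E_{a,\sigma}[W_j(\tau)]\le E_*$ and
$$\int_{-\infty}^0\!\int(\partial_\tau W_j)^2=\int_{-\infty}^{\tau_j}\!\int V_\tau^2\to0.$$
So a subsequence converges, with its gradient, to a bounded Lipschitz function $W(y)$ such that
$$-\Delta W=2^*|W|^{2^*-2}W,\qquad|W(0)|\ge\tfrac12,\qquad\E_{0,\sigma}[W]\le E_*\quad\text{for all }\sigma>0.$$

Let $\phi=e^{-|y|^2/4\sigma}$. Multiplying the equation by $W\phi$ gives
\begin{equation}\label{eq:W}
2^*\int|W|^{2^*}\phi=\int|\nabla W|^2\phi-\frac12\int W^2\Delta\phi.
\end{equation}
Since $-\Delta\phi\le\frac n{2\sigma}\phi$, $\frac n{4\cdot2^*}=\frac{n-2}8$ and $\frac12-\frac1{2^*}=\frac1n$, we deduce
$$\E_{0,\sigma}[W]\ge\frac{(4\pi)^{-n/2}}n\int|\nabla W|^2\phi.$$
Letting $\sigma\to\infty$ and using \eqref{eq:Estar},
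\begin{equation}\label{eq:I}
I:=\int|\nabla W|^2\le\big(\pi(n-2)\big)^{\frac n2}(2^*)^{-\frac{n-2}2}.
\end{equation}
As $n\ge3$, $W-k\in L^{2^*}$ for some constant $k$. Being Lipschitz, $W$ tends to $k$ at infinity. So $k$ solves the equation, that is, $k=0$. As $\sigma\to\infty$, $\Delta\phi$ tends to $0$ uniformly and stays bounded in $L^{n/2}$, so the last term of \eqref{eq:W} tends to $0$. Hence
$$I=2^*\int|W|^{2^*}\le2^*(I/S_n)^{2^*/2},\qquad S_n=\pi n(n-2)\Big(\frac{\Gamma(n/2)}{\Gamma(n)}\Big)^{\frac2n},$$
by the sharp Sobolev inequality $S_n\|W\|_{L^{2^*}}^2\le\|\nabla W\|_{L^2}^2$ \cite{Ta}. Since $I>0$, this means $I\ge S_n^{n/2}(2^*)^{-\frac{n-2}2}$. But $\Gamma'(x)/\Gamma(x)<\log x$ gives $\Gamma(n)/\Gamma(n/2)<n^{n/2}$, so $S_n>\pi(n-2)$. This contradicts \eqref{eq:I}. Proposition \ref{pr:rig} and Theorem \ref{th:crit} are proved.
\end{proof}

\section{Exact rate and limit at a blow-up point}\label{s:lim}
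We prove Theorem \ref{th:lim}. We use the following standard consequences of \eqref{eq:RV} (see \cite[Section 1.5]{BGT}). The convergence in \eqref{eq:RV} is uniform for bounded $L$. We have $zf/F\to p+1$, and \eqref{eq:SC} holds with any exponent larger than $p$, so Theorem \ref{th:rate} applies. Finally, as $t\to T$,
\begin{equation}\label{eq:kar}
\frac{(T-t)f(v(t))}{v(t)}\to\frac1{p-1},\qquad\frac{v(T+\tau(T-t))}{v(t)}\to|\tau|^{-\frac1{p-1}},
\end{equation}
locally uniformly in $\tau<0$. We also need the following result.

\begin{lemm}[\textbf{Liouville theorem, Merle and Zaag \cite{MZ}}]\label{le:MZ}
Assume \eqref{eq:p}. Let $U$ solve $U_\tau=\Delta U+|U|^{p-1}U$ in $\R^n\times(-\infty,0)$, with $|U|\le C|\tau|^{-\frac1{p-1}}$. Then $U\equiv0$, or $U=\pm\kappa(\tau_0-\tau)^{-\frac1{p-1}}$ for some $\tau_0\ge0$.
\end{lemm}

Given $x_k\in\R^n$ and $t_k\to T$, set
$$U_k(y,\tau)=\frac{u\big(x_k+y\sqrt{T-t_k},\,T+\tau(T-t_k)\big)}{v(t_k)}.$$
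By Theorem \ref{th:rate}, \eqref{eq:kar} and parabolic estimates, a subsequence converges locally uniformly in $\R^n\times(-\infty,0)$. The limit $U$ solves $U_\tau=\Delta U+\frac1{p-1}|U|^{p-1}U$, and $|U|\le C|\tau|^{-\frac1{p-1}}$. Lemma \ref{le:MZ}, applied to $\kappa U$, gives
\begin{equation}\label{eq:lim}
U\equiv0\qquad\text{or}\qquad U=\pm(\tau_0-\tau)^{-\frac1{p-1}},\quad\tau_0\ge0.
\end{equation}
We combine this with two lemmas.

\begin{lemm}[\textbf{Trapping}]\label{le:trap}
Let $0<\varepsilon<a<1$. There are $\eta\in(0,1)$ and $t_*<T$ such that, if $x\in\R^n$, $t\in[t_*,T)$ and $|u(x,t)|\le av(t)$, then $|u(x,t')|\le\varepsilon v(t')$ for all $t'\in[T-\eta(T-t),T)$.
\end{lemm}

\begin{lemm}[\textbf{Nondegeneracy}]\label{le:nd}
There is $\varepsilon_0>0$ such that, if $|u|\le\varepsilon_0v$ in a neighborhood of $(x_0,T)$, then $x_0$ is not a blow-up point.
\end{lemm}

\begin{proof}[\textbf{Proof of Theorem \ref{th:lim} admitting Lemmas \ref{le:trap} and \ref{le:nd}}]
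By \eqref{eq:lim}, $|U(0,-1)|\le1$ for every choice of $(x_k,t_k)$. Hence $\limsup\|u(t)\|_\infty/v(t)\le1$. If the lower limit were less than $1$, Lemma \ref{le:trap} would give $\|u(t)\|_\infty/v(t)\to0$, against \eqref{eq:rate}.

Suppose that $\liminf|u(x_0,t)|/v(t)<a<1$, and take $\varepsilon<\min\{a,\varepsilon_0\}$. At some time $t\ge t_*$, we have $|u(x,t)|<av(t)$ for all $x$ near $x_0$. By the two lemmas, $x_0$ is not a blow-up point. Therefore, at a blow-up point, $|u(x_0,t)|/v(t)\to1$, and by continuity the sign of $u(x_0,t)$ is eventually constant. Since the limits \eqref{eq:lim} do not depend on $y$, the convergence is locally uniform in $y$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{le:trap}}]
If $U$ is as in \eqref{eq:lim} and $|U(0,-1)|\le a$, then $U\equiv0$ or $\tau_0\ge a^{1-p}-1>0$. So there is $\eta=\eta(a,\varepsilon,p)\in(0,1)$ such that $|U(0,\tau)|\le\frac\varepsilon2|\tau|^{-\frac1{p-1}}$ for $-\eta\le\tau<0$. By compactness and \eqref{eq:kar}, there is $t_*$ such that the conclusion holds whenever $\eta^2\le\frac{T-t'}{T-t}\le\eta$. As $\varepsilon<a$, we can apply this again from the time $T-\eta(T-t)$, and conclude by induction.
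\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{le:nd}}]
We adapt the argument of \cite{GK89}. For $2z_0\le|z|\le\varepsilon_0v(t)$, Lemmas \ref{le:f} and \ref{le:ode} give
$$\frac{|f(z)|}{|z|}\le C\,\frac{F(|z|)}{z^2}\le C\varepsilon_0^{\mu-2}\frac{F(v)}{v^2}\le\frac{\alpha}{T-t},\qquad\alpha=C'\varepsilon_0^{\mu-2}.$$
Choose $\varepsilon_0$ so that $\alpha(p+1)<1$. Assume $|u|\le\varepsilon_0v$ for $|x-x_0|<d$ and $t$ near $T$. We have $|f(z)|\le C(1+|z|^{p+1})$, and by Theorem \ref{th:rate}, $\|u(t)\|_\infty$ is bounded by a power of $(T-t)^{-1}$. By Kato's inequality, $Z=(T-t)^\alpha|u|$ therefore satisfies, for some $N>0$ and $t$ near $T$,
$$Z_t-\Delta Z\le C+C(T-t)^{-N}\mathbf 1_{\{|x-x_0|\ge d\}}.$$
For $|x-x_0|\le d/2$ and $t'<t$, the heat kernel centered at $x$ at time $t-t'$ gives mass at most $Ce^{-cd^2/(T-t')}$ to the set $\{|x'-x_0|\ge d\}$. So Duhamel's formula shows that $Z$ is bounded for $|x-x_0|\le d/2$. In this ball, $|f(u)|\le C(T-t)^{-\alpha(p+1)}$, which is integrable in time. A second use of Duhamel's formula, now for $u$, shows that $u$ is bounded for $|x-x_0|\le d/4$.
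\end{proof}

\appendix
\renewcommand*{\thesection}{\Alph{section}}
\counterwithin{theo}{section}

\section{Appendix A}
Here we assume \eqref{eq:AR} and \eqref{eq:SC} with any $p>1$, and we keep the notation $\delta=\frac4{p-1}-(n-2)$. Let $z_1=2z_0$. The constants $c,C$ are universal.

\begin{lemm}\label{le:f}
$(i)$ For $|z|\ge z_1$, the ratios of $F(z)$, $F(|z|)$ and $zf(z)$ lie between $c$ and $C$.\\
$(ii)$ For $z\ge z_1$ and $L\ge1$, $\;L^\mu F(z)\le F(Lz)\le CL^{p+1}F(z)$.\\
$(iii)$ For $r\le\ell(z_1)$ and $0<\eta\le1$,
$$c\,\eta^{-\frac2{p-1}}\le\frac{\Psi(\eta r)}{\Psi(r)}\le\eta^{-\frac2{\mu-2}},\qquad\Theta(r)\le C\eta^\delta\,\Theta(\eta r).$$
$(iv)$ There is $r_0=r_0(f)\le\min\{1,\ell(z_1)\}$ such that, for $r\le r_0$ and $\zeta\in\R$,
$$\zeta f_r(\zeta)\ge\mu F_r(\zeta)-1,\qquad F_r(\zeta)\ge-1,\qquad|\zeta|^\mu\le C(1+|F_r(\zeta)|),$$
and $|f_r(\zeta)|\le C|\zeta|^{\mu-1}+r^2$ if $|\zeta|\le1$.\\
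$(v)$ If $0<\varepsilon<1$ and $\varepsilon\Psi(r)\ge z_1$, then $\zeta^2\le\varepsilon^2+C\varepsilon^{1-p}|F_r(\zeta)|$ for all $\zeta\in\R$.
\end{lemm}

\begin{proof}
$(i)$ By \eqref{eq:AR}, $f(z)$ has the sign of $z$ for $|z|\ge z_0$, and $F(z)\le zf(z)/\mu$. By \eqref{eq:SC}, $F(z)\ge F(z)-F(z/2)\ge K^{-1}2^{-p-1}zf(z)$ and $|f(-z)|\le K|f(z)|$.

$(ii)$ By \eqref{eq:AR}, $F(z)/z^\mu$ is nondecreasing. The upper bound follows from $(i)$ and \eqref{eq:SC}.

$(iii)$ Let $L=\Psi(\eta r)/\Psi(r)\ge1$. Then $F(L\Psi(r))/F(\Psi(r))=L^2\eta^{-2}$, so $(ii)$ gives $L^{\mu-2}\le\eta^{-2}\le CL^{p-1}$.

$(iv)$ Take $r_0$ so small that $|zf(z)|+\mu|F(z)|\le F(\Psi(r_0))$ and $|f(z)|\le\Psi(r_0)$ for $|z|\le z_1$. This settles the case $\Psi(r)|\zeta|\le z_1$. Otherwise, the first two inequalities follow from \eqref{eq:AR}. Moreover, $(i)$ and $(ii)$ give $F_r(\zeta)\ge c|\zeta|^\mu$ if $|\zeta|\ge1$, and $|\zeta f_r(\zeta)|\le CF_r(|\zeta|)\le C|\zeta|^\mu$ if $|\zeta|\le1$.

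$(v)$ By $(i)$ and $(ii)$, $F_r(\zeta)\ge c|\zeta|^{p+1}\ge c\,\varepsilon^{p-1}\zeta^2$ for $\varepsilon\le|\zeta|\le1$, and $F_r(\zeta)\ge c\,\zeta^2$ for $|\zeta|\ge1$.
\end{proof}

\begin{lemm}\label{le:ode}
For $t$ close to $T$, the ratios $\ell(v(t))^2/(T-t)$ and $v(t)/\Psi(\sqrt{T-t})$ lie between $c$ and $C$. If $u$ blows up at time $T$, then $\|u(t)\|_\infty\ge c\,v(t)$ for $t$ close to $T$.
\end{lemm}

\begin{proof}
We have $T-t=\int_v^\infty dz/f(z)$. By Lemma \ref{le:f}$(i)$ and $(ii)$, this is comparable to $v^2\int_1^\infty L\,dL/F(Lv)$, hence to $\ell(v)^2$. Lemma \ref{le:f}$(iii)$ then gives the second ratio. Next, if $M=\|u(t)\|_\infty$ is large, then $|f|\le CM/\ell(M)^2$ on $[-2M,2M]$. By Duhamel's formula, $|u|\le2M$ during a further time $c\,\ell(M)^2$. So $T-t\ge c\,\ell(M)^2$, and we conclude by Lemma \ref{le:f}$(iii)$.
\end{proof}

\section{Appendix B}
The next lemma, applied to $U$ with $g=f_r(U)$, justifies \eqref{eq:id1} and \eqref{eq:id2}. We write $\|\cdot\|$ for the norm of $L^2(\Omega,\varphi\,dx)$, with $\varphi=e^{-|x|}$.

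\begin{lemm}\label{le:id}
Let $\Omega$ be open, $u_0\in L^\infty(\Omega)$ and $g\in L^\infty(\Omega\times(0,t_*))$. Let $u$ be the solution of the Dirichlet problem $u_t=\Delta u+g$, $u(0)=u_0$, given by Duhamel's formula. Then
\begin{equation}\label{eq:lin}
\sup_{0<t<t_*}\big(\|u\|^2+t\|\nabla u\|^2\big)+\int_0^{t_*}\big(\|\nabla u\|^2+t\|u_t\|^2\big)\le C(t_*)\Big(\|u_0\|^2+\int_0^{t_*}\|g\|^2\Big).
\end{equation}
The functions $\|u\|^2$ and $\|\nabla u\|^2$ are locally absolutely continuous on $(0,t_*]$, and
\begin{align*}
\frac12\frac d{dt}\|u\|^2&=-\|\nabla u\|^2-\int u\nabla u\cdot\nabla\varphi+\int gu\varphi,\\
\frac12\frac d{dt}\|\nabla u\|^2&=-\|u_t\|^2-\int u_t\nabla u\cdot\nabla\varphi+\int gu_t\varphi.
\end{align*}
\end{lemm}

\begin{proof}
Suppose first that $u_0$ and $g$ vanish outside a ball. The Dirichlet Laplacian is self-adjoint in $L^2(\Omega)$, with domain $\mathcal D=\{\phi\in H^1_0:\Delta\phi\in L^2\}$. Hence $u\in C([0,t_*];L^2)\cap L^2(0,t_*;H^1_0)$, and for every $\varepsilon>0$,
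$$u\in H^1(\varepsilon,t_*;L^2)\cap L^2(\varepsilon,t_*;\mathcal D)\subset C([\varepsilon,t_*];H^1_0).$$
Multiplication by $\varphi$ preserves $H^1_0$, so the first identity follows by testing with $u\varphi$. If $\tilde u$ is a mollification of $u$ in time, then $\varphi\tilde u_t\in H^1_0$ and
$$\frac12\frac d{dt}\|\nabla\tilde u\|^2=-\int\big(\varphi\Delta\tilde u+\nabla\tilde u\cdot\nabla\varphi\big)\tilde u_t.$$
Passing to the limit gives the second identity. Estimate \eqref{eq:lin} follows from the first identity, the second one multiplied by $t$, the bound $|\nabla\varphi|\le\varphi$ and Gronwall's lemma.

In general, multiply $u_0$ and $g$ by $\mathbf 1_{\{|x|<k\}}$. The corresponding solutions converge pointwise to $u$. By \eqref{eq:lin} applied to their differences, they also converge in the norms on its left-hand side. So \eqref{eq:lin} and the integrated forms of both identities pass to the limit.
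\end{proof}

\end{document}
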